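\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Improve}{\textsc{Improve}}
\newcommand{\Descend}{\textsc{Descend}}
\newcommand{\Dive}{\textsc{Dive}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sm}{\setminus}

\title{Breaking the Square-Root Barrier for LP-Type Problems\\ and Strategy Improvement}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Energy games, stochastic games and linear programs all belong to the class of \emph{LP-type problems}. Since 1992, the best published algorithms for this class have had a running time whose exponent is of order at least $\sqrt d$, where $d$ is the dimension.

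In this paper, we lower the exponent to $d^{\sqrt2-1+\varepsilon}$ for every $\varepsilon>0$. In particular, every LP-type problem with $n$ constraints can be solved with an expected number of $O(dn)+2^{O(d^{0.415})}$ violation tests, basis computations and comparisons of bases. The algorithm uses no numerical structure, so it also speeds up black-box strategy improvement. Our main technique turns a depth-bounded version of the random facet algorithm into a faster algorithm with the same interface, and this step can be repeated. We also show that randomization is necessary: deterministic algorithms need $2^{\Omega(d)}$ operations.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

A haulier must choose one outgoing road at each of her $d$ depots, so that her trucks can set out with as little fuel as possible whatever detours are forced on them. She knows nothing about the fuel consumption on the $n$ roads, but she has an adviser. Shown two plans, he tells her which one is better. Shown one plan and a list of roads that she is willing to use, he either hands her a better plan on these roads or confirms that there is none. How often must she consult him to find the best plan?

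This is \emph{strategy improvement} for an energy game, with the weights hidden from view. We call the general question an \emph{improvement problem}. There is a set of $n$ elements (the roads) and a family of \emph{bases} (the plans), each having a value and at most $d$ elements. An oracle improves a given basis inside a given subset. Every \emph{LP-type problem} of dimension $d$, in the sense of Sharir and Welzl~\cite{SW92}, is an improvement problem. Formal definitions are in Section~\ref{sec:prelim}.

\paragraph{Related Work.}
Chatterjee, Henzinger, Krinninger and Nanongkai~\cite{CHKN14} solve energy games with special weights in polynomial time. They place these games in a chain of reductions that leads from parity games through mean-payoff and simple stochastic games to LP-type problems~\cite{Hal07}. The lower part of this chain has recently been settled. Mean-payoff games, and hence energy games, were solved in quasipolynomial and then in polynomial time~\cite{OAI26a,OAI26b,Com26}. These algorithms compute with vectors of numerical potentials, which a general LP-type problem does not provide.

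At the top of the chain, the best published bounds come from the random facet algorithms of Kalai~\cite{Kal92} and of Matou\v{s}ek, Sharir and Welzl~\cite{MSW96}. G\"artner~\cite{Gar95} extended them to abstract optimization problems, which are essentially our improvement problems. Together with Clarkson's sampling~\cite{Cla95} they give $O(dn)+2^{O(\sqrt{d\log d})}$ primitive operations~\cite{GW96}. They were applied to games in~\cite{Lud95,BV07,Hal07}. Matou\v{s}ek~\cite{Mat94} showed that the analysis of random facet is nearly tight. Later work reduced the logarithmic factor~\cite{HZ15,Zwi26} and, for binary cubes, the constant in the exponent~\cite{HZ26}. In all of these bounds the exponent is of order at least $\sqrt d$.

\paragraph{Our Contributions.}
Our first contribution is an algorithm whose exponent is a smaller power of~$d$. A \emph{primitive operation} is a violation test, a basis computation, or a comparison of the values of two bases.

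\begin{theorem}\label{thm:lp}
For every fixed $\varepsilon>0$ there is a Las Vegas algorithm that solves any LP-type problem with $n$ constraints and dimension at most $d$ with an expected number of
\[
O(dn)+2^{O\left(d^{\sqrt2-1+\varepsilon}\right)}
\]
primitive operations.
\end{theorem}

Note that $\sqrt2-1<0.415$. We obtain Theorem~\ref{thm:lp} from the following more general result.

\begin{theorem}\label{thm:imp}
For every fixed $\varepsilon>0$ there is a Las Vegas algorithm that solves any improvement problem with $n$ elements and bases of size at most $d$ in $\exp\bigl(d^{\sqrt2-1+\varepsilon}(\log n)^{O(1)}\bigr)$ expected steps.
\end{theorem}

As an illustration, take a discounted turn-based stochastic game in which the maximizer has $n$ actions in total. Let the bases be her positional strategies, valued by the sum over all states of the payoff against a best response. Looking for an improving switch implements the oracle (see, e.g.,~\cite{Zwi26}). Thus $2^{O(n^{0.415})}$ strategy evaluations suffice in expectation, whatever the rewards, probabilities and discount factor. The corresponding bound for random facet is $2^{O(\sqrt n)}$.

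Unlike random facet, our algorithm compares the values of two bases, and it returns to bases found earlier. It is therefore not a pivoting rule. For energy games themselves it is of course slower than the polynomial-time algorithms mentioned above.

Our second contribution shows that subexponential algorithms for LP-type problems cannot be derandomized. G\"artner~\cite{Gar95} proved such a bound for abstract optimization problems, where the adversary does not have to respect the LP-type axioms.

\begin{theorem}\label{thm:det}
Every deterministic algorithm needs $2^{\Omega(d)}$ primitive operations on some LP-type problem with dimension at most $d$ and at most $2d$ constraints.
\end{theorem}

This is tight up to the constant in the exponent, since there are at most $4^d$ bases.

\section{Preliminaries}\label{sec:prelim}

We write $G+h$ for $G\cup\{h\}$. By $\mu_q$ we denote the distribution of a random subset of the current ground set that contains each element independently with probability $q$. If a family of sets is closed under taking subsets, then its $\mu_q$-measure does not increase with $q$.

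\paragraph{LP-Type Problems.}
An \emph{LP-type problem} is a finite set $H$ of constraints with a function $w$ from $2^H$ to a totally ordered set, satisfying two axioms for all $F\subseteq G\subseteq H$ and $h\in H$.
\begin{itemize}
\item \emph{Monotonicity:} $w(F)\le w(G)$.
\item \emph{Locality:} if $w(F)=w(G)$ and $w(G+h)>w(G)$, then $w(F+h)>w(F)$.
\end{itemize}
A \emph{basis} is a set whose proper subsets all have smaller value. The \emph{dimension} is the largest size of a basis. Given an upper bound $d$ on it, we want a basis of value $w(H)$. For a basis $B$, a \emph{violation test} decides whether $w(B+h)>w(B)$. A \emph{basis computation} returns a basis inside $B+h$ of value $w(B+h)$. We use the following known result.

\begin{lemma}[Clarkson's algorithm \cite{Cla95,GW96}]\label{lem:clarkson}
An LP-type problem with $n$ constraints and dimension at most $d$ can be solved with an expected number of $O(dn+d^3\sqrt n\log n)$ violation tests and $O(d^2\log n)$ solutions of subproblems with $O(d^2)$ constraints.
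\end{lemma}

\paragraph{Improvement Problems.}
An \emph{improvement problem} consists of a set $H$ of $n$ elements, a family of subsets called bases, a value $w(B)$ for each basis, and a start basis. Ties are allowed. For a basis $B\subseteq G$, the oracle $\Improve(G,B)$ returns a basis in $G$ of larger value, or reports that $B$ is optimal in $G$. We want an optimal basis in $H$. An LP-type problem is an improvement problem with start basis $\emptyset$: by locality, $\Improve$ takes at most $n$ violation tests and one basis computation.

For $P\subseteq H$, let $v(P)$ be the largest value of a basis in $H\sm P$, or $-\infty$ if there is none. Thus $v(P)$ is the optimum after \emph{deleting} $P$, and it does not increase as $P$ grows.

\paragraph{Calls and Minors.}
A \emph{call} is a triple $(P,F,B)$, where $B$ is a basis with $F\subseteq B\subseteq H\sm P$. We say that it \emph{deletes} $P$ and \emph{fixes} $F$. A valid answer is a basis $B'\subseteq H\sm P$ with $w(B')\ge w(B)$ such that either $F\not\subseteq B'$, or $B'$ is optimal among the bases in $H\sm P$ that contain $F$. A \emph{step} is an oracle query, a comparison, a call, or a computation of length polynomial in $n$.

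Our algorithms only handle the start basis and bases received as answers. Hence every basis they handle is at least as good as the start basis. All our bounds hold for arbitrary valid answers, which may depend on the history.

The \emph{minor} of a call $(P,F,B)$ is the improvement problem on $H\sm(P\cup F)$ whose bases are the sets $B'\sm F$, for bases $B'$ with $F\subseteq B'\subseteq H\sm P$. Any algorithm for the minor can answer the call, as follows. We run it from $B\sm F$, add $F$ to its oracle queries, and add $P$ and $F$ to its own calls. If an answer does not contain $F$, we abort and return that answer. An aborted run is a prefix of a legal run on the minor, so we may ignore aborts when proving upper bounds.

\paragraph{Flat Lists.}
We need to track how close the deleted sets are to being uniformly random. A random list of subsets of an $n$-element set $H$ is \emph{$W$-flat} if every $P\subseteq H$ occurs in it at most $W/\binom{n}{|P|}$ times in expectation.

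\begin{lemma}\label{lem:flat}
Consider a $W$-flat list.
\begin{enumerate}
\item[(a)] Suppose each entry $P_1$ generates a list of subsets $P_2$ of $H\sm P_1$ that is $W'$-flat conditionally on the past. Then the list of the unions $P_1\cup P_2$ is $(n+1)WW'$-flat.
\item[(b)] Suppose each entry is replaced by at most $M$ of its subsets, each lacking at most $r$ of its elements. Then the result is $M(n+1)^rW$-flat.
\item[(c)] Suppose each entry has at least $k$ elements and is replaced by a uniformly random $k$-subset. Then the result is $(n+1)W$-flat, and each set $Z$ occurs at most $(n+1)^2W\mu_{k/n}(Z)$ times in expectation.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the identity $\binom na\binom{n-a}j=\binom n{a+j}\binom{a+j}j$.

For (a), the splits of $P$ with a given size of $P_1$ contribute at most $WW'/\binom n{|P|}$ together. For (b), the supersets of $P$ with $j$ further elements contribute at most $MW\binom{|P|+j}{j}/\binom n{|P|}$, and $\sum_{j\le r}\binom nj\le(n+1)^r$. For (c), the supersets of $Z$ of a given size contribute at most $W/\binom nk$. Finally, $\binom nk\mu_{k/n}(Z)\ge1/(n+1)$, because $k$ is a most likely size under $\mu_{k/n}$.
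\end{proof}

\paragraph{Reductions.}
The following interface is the central notion of this paper.

\begin{definition}\label{def:red}
An exponent $\gamma$ is \emph{attainable} if there are a constant $c$ and a Las Vegas algorithm, called a \emph{reduction}, with the following properties. It is given an improvement problem with $n$ elements and integers $1\le\ell,b\le n/16$, and it solves the problem using the oracle, comparisons and calls. Writing
\[
x=1+\ell b/n\qquad\text{and}\qquad L=\lceil\log_2n\rceil,
\]
we require:
\begin{enumerate}
\item[(R1)] Every call deletes at least $\ell$ elements or fixes at least $b$ elements. It deletes at most $2\ell$ and fixes at most $2b$ elements.
\item[(R2)] The expected number of steps is at most $\exp(L^cx^\gamma)$.
\item[(R3)] The list of the sets deleted by the calls is $\exp(L^cx)$-flat.
\end{enumerate}
A call is \emph{deep} if it deletes at least $\ell$ elements.
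\end{definition}

\section{Random Facet with Bounded Depth}\label{sec:rf}

In this section we cast the algorithms of Kalai~\cite{Kal92} and G\"artner~\cite{Gar95} as a reduction. The procedure and the recurrence for (R2) follow their ideas. What we add is property (R3).

\begin{proposition}\label{pro:half}
The exponent $1/2$ is attainable.
\end{proposition}

The procedure $\Descend(P,B)$ finds an optimal basis in $H\sm P$, starting from a basis $B\subseteq H\sm P$. We first invoke it with $P=\emptyset$.
\begin{enumerate}
\item If $|P|=\ell$, return the answer to the call $(P,\emptyset,B)$.
\item Record $B$ and set $F=B$. While $|F|\ge b$, do the following.
\begin{itemize}
\item Choose $F_0\subseteq F$ of size $b$. Make a call that deletes $P$, fixes $F_0$ and starts from the last recorded basis. Let $B'$ be the answer.
\item If $F_0\subseteq B'$, query $\Improve(H\sm P,B')$. If $B'$ is optimal, return it. Otherwise replace $B'$ by the better basis, which cannot contain $F_0$.
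\item Record $B'$ and replace $F$ by the smaller set $F\cap B'$.
\end{itemize}
\item Choose $h\in H\sm(P\cup F)$ uniformly at random. Some recorded basis $B_h$ avoids $h$. Compute $B'=\Descend(P+h,B_h)$.
\item Query $\Improve(H\sm P,B')$. If $B'$ is optimal, return it. Otherwise return $\Descend(P,B'')$, where $B''$ is the better basis.
\end{enumerate}
Correctness and (R1) are immediate.

\paragraph{Running Time.}
An element $h\notin P$ is \emph{forced} in an invocation if $v(P+h)<w(B)$. The \emph{slack} of the invocation is $b$ minus the number of forced elements. Forced elements belong to all recorded bases and hence to $F$. So an invocation with slack at most $0$ never reaches step~3. The invocation made in step~3 has no more slack than its parent.

Sort the unforced elements by increasing $v(P+h)$. If the chosen element has rank $r$, then $w(B'')>v(P+h)$, so the invocation made in step~4 has at least $r$ more forced elements. Call that invocation \emph{idle} if its slack is at most $0$. A \emph{leaf} is a non-idle invocation that does not reach step~3.

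Let $N(k,j)$ be the worst-case expected number of leaves generated by a non-idle invocation with $|P|=\ell-k$ and slack at most $j$. Then $N(0,j)=N(k,0)=1$. Step~3 chooses among at least $n/2$ elements, so
\[
N(k,j)\le\max\Bigl\{1,\;N(k-1,j)+\frac2n\sum_{i=1}^{j-1}N(k,i)\Bigr\}.
\]
Put $\alpha=\sqrt{2b/(n\ell)}\le1/2$ and $\beta=2/(n\alpha)$. Since $\sum_{i=1}^{j-1}(1+\beta)^i\le(1+\beta)^j/\beta$, induction gives $N(k,j)\le(1-\alpha)^{-k}(1+\beta)^j$. Therefore
\[
N(\ell,b)\le e^{2\alpha\ell+\beta b}\le e^{3\sqrt{2x}}.
\]
Following step~3 repeatedly leads from any non-idle invocation to a leaf. So there are at most $\ell+1$ non-idle invocations per leaf, and at most as many idle ones. Each invocation takes $O(n)$ steps of its own. This proves (R2).

\paragraph{Flatness.}
Suppose a set $P$ of size $i<\ell$ has just been entered, initially or through step~3. Consider the chain of invocations for $P$ that are linked by step~4. Each execution of step~3 in this chain chooses a given $h$ with probability at most $1/(n-i-b)$. It is followed by another such execution with probability at most $b/(n-i-b)$, because this requires a rank below $b$. Summing the geometric series, the expected number of times $h$ is chosen is at most
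\[
\frac1{n-i-2b}\le\frac{e^{3b/n}}{n-i}.
\]
Multiplying along each ordering of a set $P$ shows that $P$ is entered at most $e^{3x}/\binom n{|P|}$ times in expectation. Each entry leads to at most $b+1$ invocations for $P$, and each of these makes at most $n$ calls. This proves (R3) and completes the proof of Proposition~\ref{pro:half}.

\section{Robust Values Have Small Witnesses}\label{sec:robust}

This section proves the structural fact behind our algorithm. For $P\subseteq H$, $0<p\le1/2$ and $\Lambda\ge1$, define the \emph{robust value} $u(P;p,\Lambda)$ as the largest $t$ in the range of $v$ such that
\[
\Pr_{Z\sim\mu_p}\bigl[v(P\cup Z)\ge t\bigr]\ge e^{-\Lambda}.
\]
It is the best value that has a noticeable chance of surviving a further random deletion. It does not increase with $P$ or $p$, and it does not decrease with $\Lambda$. By definition,
\begin{equation}\label{eq:u}
u(P;p,\Lambda)\le v(P)\qquad\text{and}\qquad\Pr_{Z\sim\mu_p}\bigl[v(P\cup Z)>u(P;p,\Lambda)\bigr]<e^{-\Lambda}.
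\end{equation}

Suppose we delete a random set $Y$ and then put back a part $R$ of it. Reaching the new optimum may need all of $R$. Reaching the new robust value needs only a few of its elements, however $R$ was chosen.

\begin{lemma}[Witness Lemma]\label{lem:witness}
Let $n\ge16$, $\Lambda\ge1$, $q>0$ and $32q\ln^2(4n)\le p\le1/2$. With probability at least $1-2e^{-\Lambda}$, a set $Y\sim\mu_q$ has the following property. Every $R\subseteq Y$ has a subset $S$ with
\[
|S|\le\Lambda\qquad\text{and}\qquad v(Y\sm S)\ge u(Y\sm R;p,\Lambda).
\]
\end{lemma}

The idea is to delete the elements of $R$ again one by one, paying for each with a slightly smaller $p$ and a slightly larger $\Lambda$. Section~\ref{sec:harm} shows that this payment suffices for all but a few elements. Section~\ref{sec:witness} shows that the process is unlikely to get blocked.

\subsection{Few Elements Are Harmful}\label{sec:harm}

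\begin{lemma}\label{lem:harm}
Let $0<\delta<p$, and let $X$ be the set of all $h$ with $u(P+h;p-\delta,\Lambda+1/n)<u(P;p,\Lambda)$. Then
\[
|X|\le\max\Bigl\{\frac{8\Lambda}{p-\delta},\;\frac{\ln(4n)}\delta\Bigr\}.
\]
\end{lemma}

\begin{proof}
Put $t=u(P;p,\Lambda)$, $p'=p-\delta$ and $\varphi(Q)=\Pr_{Z\sim\mu_{p'}}[v(Q\cup Z)\ge t]$. Every $h\in X$ satisfies $\varphi(P+h)<e^{-\Lambda-1/n}$.

First suppose that $\varphi(P)\ge2e^{-\Lambda}$. We argue as in the entropic proof of Chang's inequality~\cite{IMR14}. Let $\pi$ be the law of $Z\sim\mu_{p'}$ conditioned on $v(P\cup Z)\ge t$. Its relative entropy with respect to $\mu_{p'}$ is $\ln(1/\varphi(P))\le\Lambda$. Since $\mu_{p'}$ is a product measure, this is at least the sum of the relative entropies of the marginals. Under $\pi$, an element $h\in X$ is present with probability $p'\varphi(P+h)/\varphi(P)\le p'/2$. For $a\le p'$, the relative entropy of a coin with bias $a$ from a coin with bias $p'$ is at least $(p'-a)^2/(2p')$. Hence $|X|\,p'/8\le\Lambda$.

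Now suppose that $\varphi(P)<2e^{-\Lambda}$. Let $Z\sim\mu_{p'}$ and $Z'\sim\mu_\delta$ be independent. Their union has density at most $p$, so $v(P\cup Z\cup Z')\ge t$ with probability at least $e^{-\Lambda}$. Given $Z'$, this event has probability at most $e^{-\Lambda-1/n}$ if $Z'$ meets $X$, and at most $2e^{-\Lambda}$ otherwise. Therefore $1\le e^{-1/n}+2e^{-\delta|X|}$. As $1-e^{-1/n}\ge1/(2n)$, we get $\delta|X|\le\ln(4n)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:witness}}\label{sec:witness}

For $1\le s\le n$ let
\[
\delta_s=\frac{16q\ln(4n)}s,\qquad p_s=p-\sum_{j=s+1}^n\delta_j,\qquad U_s(P)=u\Bigl(P;\,p_s,\,\Lambda+\frac{n-s}n\Bigr).
\]
Then $p_s\ge p/2$ and $U_s(P)\ge u(P;p,\Lambda)$. For $s>\Lambda$, let $X_s(P)$ be the set of all $h$ with $U_{s-1}(P+h)<U_s(P)$. By Lemma~\ref{lem:harm} and $\ln(4n)\ge4$,
\[
|X_s(P)|\le\max\Bigl\{\frac{32\Lambda}p,\;\frac s{16q}\Bigr\}=\frac s{16q}.
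\]

Call a set $S\subseteq Y$ of size $s>\Lambda$ \emph{blocked} if $S\subseteq X_s(Y\sm S)$. We count blocked sets by fixing $P=Y\sm S$ first, in the style of Clarkson and Shor~\cite{CS89}. For disjoint $P$ and $S$ we have $\mu_q(P\cup S)\le(2q)^s\mu_q(P)$. So the expected number of blocked sets of size $s$ is at most
\[
\sum_P\mu_q(P)\binom{|X_s(P)|}s(2q)^s\le\Bigl(\frac e{16q}\Bigr)^s(2q)^s\le e^{-s}.
\]
Summing over $s>\Lambda$, with probability at least $1-2e^{-\Lambda}$ no set is blocked.

Assume that no set is blocked, and let $R\subseteq Y$. If $|R|\le\Lambda$, take $S=R$ and use~\eqref{eq:u}. Otherwise start with $S=R$. While $|S|>\Lambda$, remove from $S$ an element outside $X_{|S|}(Y\sm S)$. This never decreases $U_{|S|}(Y\sm S)$. At the end,
\[
v(Y\sm S)\ge U_{|S|}(Y\sm S)\ge U_{|R|}(Y\sm R)\ge u(Y\sm R;p,\Lambda).
\]
This completes the proof of Lemma~\ref{lem:witness}.

\section{Faster Reductions from Slower Ones}\label{sec:boost}

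We now prove Theorems~\ref{thm:lp} and~\ref{thm:imp}. Both follow from the next proposition.

\begin{proposition}\label{pro:boost}
If $\gamma\in(0,1/2]$ is attainable, then so is $(1+\gamma)/(3+\gamma)$.
\end{proposition}

\paragraph{Main Idea.}
By (R3) and~\eqref{eq:u}, a reduction that starts above the robust value is unlikely to make any deep call. So we try to reach the robust value first, using only polynomially many calls that fix nothing.

We run the given reduction until it has deleted a nearly random set $Y$. By the Witness Lemma with $R=Y$, putting back some small subset of $Y$ reaches the robust value. We cannot afford a separate call for each candidate subset. Instead we put back the union $R$ of a random batch of candidates and make a single call.

Now the Witness Lemma applies a second time. If we add one more random candidate to the batch, a witness is unlikely to need it. So most candidates can be finished without deep calls, and then discarded. There are many candidates, so the calls made for them must be cheap, which means that they must fix many elements. We arrange this by adding a candidate in portions of doubling size. The larger the portion, the more elements the calls fix.

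The details are in Sections~\ref{sec:param} to~\ref{sec:count}. We first derive the theorems.

\begin{proof}[Proof of Theorem~\ref{thm:imp}]
The map $\gamma\mapsto(1+\gamma)/(3+\gamma)$ is a contraction of $[0,1/2]$ with fixed point $\sqrt2-1$. By Propositions~\ref{pro:half} and~\ref{pro:boost}, the exponents $\frac12,\frac37,\frac5{12},\frac{17}{41},\dots$ are attainable. Fix one of them with $\gamma\le\sqrt2-1+\varepsilon$.

If $n<16$, query the oracle until it reports optimality. Otherwise run the reduction with $\ell=\lfloor n/16\rfloor$ and $b=\min\{d+1,\ell\}$, and answer each call by solving its minor recursively. Here $x=O(d)$. No call can fix $d+1$ elements, so by (R1) every minor has at most $n-\ell\le31n/32$ elements. The recursion therefore has depth $O(\log n)$. By (R2) the expected total number of steps is $\exp(O(L^{c+1}d^\gamma))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lp}]
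By Theorem~\ref{thm:imp} with $\varepsilon/2$, each subproblem in Lemma~\ref{lem:clarkson} takes an expected number of $T=2^{O(d^{\sqrt2-1+\varepsilon})}$ primitive operations. The total is
\[
O(dn+d^3\sqrt n\log n+d^2T\log n)=O(dn)+(dT)^{O(1)}.\qedhere
\]
\end{proof}

\subsection{Parameters and Dives}\label{sec:param}

Let $\cA$ be a reduction that attains $\gamma$ with constant $c$. Let $n,\ell,b,x,L$ be as in Definition~\ref{def:red}, and let $C$ be a sufficiently large constant depending on $c$. If $x\le L^C$, then $\cA$ itself meets the new requirements with constant $c+C$. So assume $x>L^C$, which also gives $n>4^C$. Put
\[
\lambda=\bigl\lfloor x^{1/(3+\gamma)}\bigr\rfloor,\qquad I=\lfloor\log_2\lambda\rfloor,\qquad\ell_0=\Bigl\lceil\frac{L^2\ell}{\lambda^{1+\gamma}}\Bigr\rceil,\qquad\ell_1=L^3\ell_0,
\]
and for $0\le i\le I$ put
\[
b_i=2^i\Bigl\lceil\frac b{\lambda L^{c+7}}\Bigr\rceil,\qquad\Lambda_i=2^i\lambda.
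\]
We have $\lambda\ge L^{C/4}$ and $\ell,b\ge16(x-1)\ge8\lambda^{3+\gamma}$. In particular, each rounding up at most doubles the number rounded. Using also $x\le(2\lambda)^{3+\gamma}$, we get for large $C$
\begin{gather}
\ell_0\ge8L^2\lambda^2,\qquad\ell_0b/n\le32L^2\lambda^2,\qquad\ell_1\le\ell/4,\qquad b_I\le b/2,\label{eq:par}\\
1+\frac{2\ell_1b_i}n\le1+\frac{128\Lambda_i}{L^{c+2}}\le\frac{\Lambda_i}{4L^c}.\label{eq:area}
\end{gather}

The new reduction is a recursive procedure for answering calls $(P,F,B)$, started with $P=F=\emptyset$. If $|P|\ge\ell$ or $|F|\ge b$, it passes the call on as one of its own. Otherwise it solves the minor by repeating the \emph{round} of Section~\ref{sec:round} until a round succeeds. The calls made during a round are answered recursively.

Fix such a minor. Its ground set $H'$ has size $n'\ge7n/8$, and from now on $v$ and $u$ refer to this minor. Put
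\[
q=\ell_0/n',\qquad p=\ell_1/n',\qquad u_i(Q)=u(Q;p,\Lambda_i).
\]
Since $p=L^3q$ and $n$ is large, Lemma~\ref{lem:witness} applies.

Let $Q\subseteq H'$ with $|Q|\le\ell_0$, let $B\subseteq H'\sm Q$ be a basis, let $k\in\{\ell_0,\ell_1\}$ and let $0\le i\le I$. The procedure $\Dive(Q,B,k,i)$ first queries $\Improve(H'\sm Q,B)$. Unless $B$ is optimal, it runs $\cA$ on the ground set $H'\sm Q$ from the better basis, with parameters $(k,b_i)$. These parameters are admissible by~\eqref{eq:par}, since $|H'\sm Q|\ge n/2$.

If $\cA$ is about to make a deep call, the dive stops and is \emph{stuck}. It then outputs a uniformly random $k$-subset $Z$ of the set deleted by that call, together with the start basis of that call. Otherwise the dive \emph{succeeds} and returns an optimal basis in $H'\sm Q$. Every call that the dive actually makes fixes at least $b_i$ elements.

\begin{lemma}\label{lem:dive}
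$\Dive(Q,B,k,i)$ outputs a given set $Z$ with probability at most $e^{\Lambda_i/2}\mu_{k/|H'\sm Q|}(Z)$. If $k=\ell_1$ and $w(B)\ge u_i(Q)$, then it is stuck with probability at most $e^{-\lambda/2}$.
\end{lemma}

\begin{proof}
By (R3) and~\eqref{eq:area}, the sets deleted by $\cA$ form an $e^{\Lambda_i/4}$-flat list. Since $(n+1)^2\le e^{\lambda/4}$, the first claim follows from Lemma~\ref{lem:flat}(c).

For the second claim, an output $Z$ satisfies $v(Q\cup Z)>w(B)\ge u_i(Q)$. The family of sets with $v(Q\cup Z)>u_i(Q)$ is closed under taking subsets, and $\ell_1/|H'\sm Q|\ge p$. By~\eqref{eq:u} its measure is below $e^{-\Lambda_i}$. So the dive is stuck with probability at most $e^{-\Lambda_i/2}$.
\end{proof}

\subsection{One Round}\label{sec:round}

A round starts from the start basis $B$ of the minor.
\begin{enumerate}
\item Run $\Dive(\emptyset,B,\ell_0,0)$. If it succeeds, so does the round. Otherwise it outputs a set $Y$ and a basis $B_Y\subseteq H'\sm Y$. Let $\cL$ be the family of all subsets of $Y$ with at most $\lambda$ elements.
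\item Repeat the following \emph{phase} $2\lambda L$ times, or until $\cL$ is empty.
\begin{enumerate}
\item[(a)] Let $R$ be the union of $m=4(I+1)\lambda$ independent uniformly random members of $\cL$. Let $B_\emptyset$ be the answer to the call $(Y\sm R,\emptyset,B_Y)$. Erase all marks and mark $\emptyset$.
\item[(b)] For $i=0,\dots,I$ do the following. Go through all pairs $E\subseteq E'\subseteq Y$ such that $|E'|\le\min\{\lambda,2^{i+2}\}$ and $E$ was marked before this value of $i$ was reached. For each pair run
\[
\Dive\bigl(Y\sm(R\cup E'),\,B_E,\,\ell_1,\,i\bigr).
\]
If it succeeds, mark $E'$ and store the result as $B_{E'}$.
\item[(c)] Remove all marked sets from $\cL$.
\end{enumerate}
\item Let $B^*$ be the best basis seen in this round. Run $\Dive(\emptyset,B^*,\ell_1,0)$. The round succeeds if this dive does.
\end{enumerate}
Whenever $E$ is marked, we have $w(B_E)=v(Y\sm(R\cup E))$. By~\eqref{eq:par},
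\begin{equation}\label{eq:R}
|R\cup E'|\le5L\lambda^2\le\ell_0/2.
\end{equation}

\begin{lemma}\label{lem:round}
A round succeeds with probability at least $1/2$.
\end{lemma}

\begin{proof}
Call $Y$ \emph{good} if it has the property of Lemma~\ref{lem:witness} for each of $\Lambda_0,\dots,\Lambda_I$. The sets that are not good have $\mu_q$-measure at most $\sum_i2e^{-\Lambda_i}\le4e^{-\lambda}$. By Lemma~\ref{lem:dive}, step~1 outputs such a set with probability at most $4e^{-\lambda/2}$. From now on, fix a good~$Y$.

We claim that each phase removes at least half of $\cL$ in expectation. Let $D_1,\dots,D_m$ be the members sampled in the phase. For the analysis, let $D_0$ be one more independent uniformly random member, and put $R^+=R\cup D_0$. For each $i$, choose a set $S_i\subseteq R^+$, depending on the sample only through $R^+$, with
\[
|S_i|\le\Lambda_i\qquad\text{and}\qquad v(Y\sm S_i)\ge u_i(Y\sm R^+).
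\]
The set $S_i\sm R$ consists of the elements of $S_i$ that lie in $D_0$ and in no other $D_j$. By symmetry among $D_0,\dots,D_m$, as in the sampling lemma of~\cite{Cla95,GW01},
\[
\mathbb E\,|S_i\sm R|\le\frac{\Lambda_i}{m+1}\le\frac{2^i}{4(I+1)}.
\]
By Markov's inequality and a union bound, with probability at least $3/4$ we have $|S_i\sm R|<2^i$ for all $i$.

Fix a sample for which this holds. Put $E_i=(S_0\cup\dots\cup S_i)\sm R$ for $i\le I$, and $E_{I+1}=D_0$. Then
\[
\emptyset=E_0\subseteq E_1\subseteq\dots\subseteq E_{I+1}\qquad\text{and}\qquad|E_{i+1}|\le\min\{\lambda,2^{i+2}\}.
\]
Suppose $E_i$ is marked when step~2(b) reaches $i$. Then a dive is run for the pair $(E_i,E_{i+1})$. Since $S_i\subseteq R\cup E_i$ and $R\cup E_{i+1}\subseteq R^+$, its start basis satisfies
\[
w(B_{E_i})=v\bigl(Y\sm(R\cup E_i)\bigr)\ge v(Y\sm S_i)\ge u_i(Y\sm R^+)\ge u_i\bigl(Y\sm(R\cup E_{i+1})\bigr).
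\]
By Lemma~\ref{lem:dive}, this dive marks $E_{i+1}$ except with probability $e^{-\lambda/2}$. Hence $D_0$ is marked with probability at least $3/4-(I+1)e^{-\lambda/2}\ge1/2$. This proves the claim.

Initially $|\cL|\le(n+1)^\lambda$. So $\cL$ is nonempty after step~2 with probability at most $(n+1)^\lambda n^{-2\lambda}$. Assume that it is empty. Since $Y$ is good, taking $R=Y$ in Lemma~\ref{lem:witness} gives a set $S\subseteq Y$ with $|S|\le\lambda$ and $v(Y\sm S)\ge u_0(\emptyset)$. This set was in $\cL$ and was marked in some phase. Therefore
\[
w(B^*)\ge v(Y\sm S)\ge u_0(\emptyset).
\]
By Lemma~\ref{lem:dive}, step~3 fails with probability at most $e^{-\lambda/2}$. The three failure probabilities sum to less than $1/2$.
\end{proof}

\subsection{Full Proof of Proposition~\ref{pro:boost}}\label{sec:count}

A successful round returns an optimal basis, so the new reduction is correct. By Lemma~\ref{lem:round}, each minor takes at most two rounds in expectation. We check the three requirements.

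\paragraph{Requirement (R1).}
A call is passed on only when $|P|\ge\ell$ or $|F|\ge b$. By~\eqref{eq:par}, a call made in a round deletes at most $\ell_0+2\ell_1\le\ell$ further elements and fixes at most $2b_I\le b$ further elements. So every call that is passed on has $|P|\le2\ell$ and $|F|\le2b$.

\paragraph{Requirement (R2).}
We sort the calls of a round into types.
\begin{itemize}
\item \emph{Batch calls} are made in step~2(a). There are at most $2\lambda L$ of them. By~\eqref{eq:R}, each deletes at least $\ell_0/2$ further elements.
\item \emph{Calls of type $i$} are made by dives with last parameter $i$. Each fixes at least $b_i$ further elements. There are at most $2+2\lambda L(2n+1)^{2^{i+2}}$ such dives. By (R2) for $\cA$ and~\eqref{eq:area}, each takes at most $\exp(L^c\Lambda_i^\gamma)$ expected steps. So the expected number of calls of type $i$ is at most $\exp(2^i\lambda^\gamma L^{O(1)})$.
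\end{itemize}
A path in the recursion tree contains at most $2\ell/\ell_0+1\le\lambda^{1+\gamma}$ batch calls. The types $i_1,i_2,\dots$ of its other calls satisfy
\[
\sum_j2^{i_j}\le2b/b_0\le2\lambda L^{c+7}.
\]
In particular, the tree has depth at most $\lambda^{1+\gamma}L^{O(1)}$.

The bounds on the numbers of calls hold conditionally on the past, so they multiply along a sequence of types. The expected number of nodes with a given sequence is therefore at most
\[
(4\lambda L)^{\lambda^{1+\gamma}}\cdot\exp\Bigl(\sum_j2^{i_j}\lambda^\gamma L^{O(1)}\Bigr)\le\exp\bigl(\lambda^{1+\gamma}L^{O(1)}\bigr).
\]
A bound of the same form holds for the number of sequences. It also holds for the expected number of steps that one node performs itself, since $2^I\le\lambda$. As $\lambda^{1+\gamma}\le x^{(1+\gamma)/(3+\gamma)}$, this proves (R2).

\paragraph{Requirement (R3).}
Consider one round at a node $(P,F)$. The sets deleted by the calls of a single dive form an $e^{\lambda^2}$-flat list in the ground set of that dive. This covers the dives in steps~1 and~3.

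By Lemma~\ref{lem:flat}(c), the list whose only entry is $Y$ is $e^\lambda$-flat. Step~2 uses at most $\exp(\lambda L^{O(1)})$ sets of the form $Y\sm R$ or $Y\sm(R\cup E')$, counted with repetition. By~\eqref{eq:R} and Lemma~\ref{lem:flat}(b), they form an $\exp(\lambda^2L^{O(1)})$-flat list. By Lemma~\ref{lem:flat}(a), the same is then true of the sets deleted by all calls of the round.

This is flatness in $H'=H\sm(P\cup F)$. The deleted sets have size $j\le3\ell_1$, and $|F|<b$. So passing to the ground set $H\sm P$ costs a factor of at most
\[
\binom{n'+|F|}j\Big/\binom{n'}j\le\Bigl(1+\frac b{n'-j}\Bigr)^j\le e^{6\ell_1b/n}\le\exp(\lambda^2L^{O(1)}),
\]
where the last inequality uses~\eqref{eq:par}.

Now apply Lemma~\ref{lem:flat}(a) once for each of the $\lambda^{1+\gamma}L^{O(1)}$ levels of the tree. The list of the sets $P$ at all nodes is $\exp(\lambda^{3+\gamma}L^{O(1)})$-flat. Since $\lambda^{3+\gamma}\le x$, this proves (R3) and completes the proof of Proposition~\ref{pro:boost}.

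\section{Hardness for Deterministic Algorithms}\label{sec:det}

This section proves Theorem~\ref{thm:det}. We allow the algorithm to evaluate $w$ on any set of at most $d+1$ constraints. Each primitive operation takes at most $d+2$ such evaluations, since a basis can be computed by greedy deletion.

The idea is to use two blocks of constraints. The dimension is large enough for a basis to contain one whole block, but a query cannot come close to containing both. The adversary therefore always answers in the block where the query is small.

\paragraph{The Construction.}
Any list $C_1,C_2,\dots$ of subsets of $H$ that ends with $H$ defines a function
\[
w(G)=\min\{t:G\subseteq C_t\}.
\]
This function is monotone. It is also local, because if $w(G)=t$, then $w(G+h)>t$ exactly when $h\notin C_t$.

Let $k=\lfloor d/9\rfloor$ and assume $k\ge9$, so that $d+1\le10k$. Let $H$ be the union of two disjoint blocks $H_1$ and $H_2$ of size $8k$. A \emph{term} is a $k$-subset of a block. Initially all terms are \emph{live}. A subset of a block is \emph{dead} if it contains no live term. To \emph{update block $j$} means to append to the list the sets $A\cup H_{3-j}$ for all dead $A\subseteq H_j$, in order of increasing $|A|$.

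The adversary starts with the empty list. On a query $G$, it picks $j$ with $|G\cap H_j|\le5k$, kills all terms inside $G\cap H_j$, and updates block $j$. Now $G$ lies in a listed set, so $w(G)$ is determined for good, and the adversary reports it. The output of the algorithm is treated as one more query. Finally, the adversary appends $H$.

\begin{lemma}\label{lem:dim}
The resulting LP-type problem has dimension at most $9k\le d$.
\end{lemma}

\begin{proof}
Let $w(G)=t$. We find $B\subseteq G$ with $w(B)=t$ and $|B|\le9k$.

Suppose that $C_t=A\cup H_{3-j}$ was appended in an update of block $j$. If block $3-j$ had not been updated before, let $T=\emptyset$. Otherwise $G\cap H_{3-j}$ was not dead at the latest earlier update of that block, since $G$ lies in no earlier set. In that case let $T\subseteq G\cap H_{3-j}$ be a term that was live at that update.

Put $B=(G\cap H_j)\cup T$. A set from an earlier update of block $3-j$ does not contain $T$. An earlier set from an update of block $j$ that contains $B$ would also contain $G$. Hence $w(B)=t$.

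If $C_t$ is the final set $H$, choose such a set $T$ in each of the two blocks and let $B$ be their union.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
A query kills at most $\binom{5k}k\le(5/8)^k\binom{8k}k$ terms. Suppose there are fewer than $(8/5)^k$ queries, counting the output. Then both blocks still contain a live term at the end, so $H$ occurs only at the end of the list. The output lies in an earlier set, so its value is below $w(H)$. By Lemma~\ref{lem:dim} the instance is legal, and it has $16k\le2d$ constraints.
\end{proof}

\section{Conclusion}

We have studied the most general problem in the chain of reductions that starts from energy games. On the positive side, the exponent $\sqrt d$ of the random facet algorithms is not optimal for LP-type problems: $d^{\sqrt2-1+\varepsilon}$ suffices when the values of bases can be compared. On the negative side, no deterministic algorithm is subexponential.

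We have not determined the optimal randomized exponent. The limit $\sqrt2-1$ comes from putting back about $\lambda^2$ elements in a batch in order to find a witness of size $\lambda$. Smaller batches would give a better bound. It would also be interesting to avoid the comparisons, which are used only to select $B^*$, and to achieve our bound with a monotone pivoting rule.

\end{document}
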